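\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\Pa}{\mathcal P}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The Kato square root estimate for Schr\"odinger operators on a manifold without Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the estimate $\|L^{1/2}u\|_2\simeq\|\nabla u\|_2+\|V^{1/2}u\|_2$ for elliptic systems $L$ with complex bounded measurable coefficients, on every complete non-compact manifold with the doubling property and a Gaussian upper bound for the heat kernel. No Poincar\'e inequality is assumed. The vector bundle, the metric connection, the potential $V\ge0$ and the open set on which $L$ acts are arbitrary. Neumann and mixed conditions are covered as soon as a Sobolev inequality holds. The last section applies the method to Dirac operators.
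\end{abstract}

\tableofcontents

\section{Introduction}
Our purpose is to prove the $L^2$ boundedness of the Riesz transforms $\nabla L^{-1/2}$ and $V^{1/2}L^{-1/2}$, together with the reverse inequality, when $L$ is a Schr\"odinger operator with rough complex coefficients on a Riemannian manifold $M$.

For $L=-\Delta+V$ this is the identity
\begin{equation}\label{id}
\|L^{1/2}u\|_2^2=\|\nabla u\|_2^2+\|V^{1/2}u\|_2^2,
\end{equation}
on which the whole $L^p$ theory rests. Coulhon--Duong \cite{CD} and Sikora \cite{Si} reached $1<p<2$ under the doubling property $(D)$ and the heat kernel upper bound $(UE)$. Badr--Ben Ali \cite{BB} treated $p>2$ and the reverse inequalities under a Poincar\'e inequality and a reverse H\"older condition on $V$. For $V=0$ and $p<2$, all geometric hypotheses were recently removed in \cite{CJLL}. Once the coefficients are not Hermitian, \eqref{id} is lost. Whether it survives as an equivalence is the square root problem of Kato and Lions \cite{Ka,Li}.

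In $\mathbb R^n$ the problem was solved by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}, and in \cite{AHMT} for systems. Bailey \cite{Ba} added a class of potentials containing $RH_2$. On open sets, \cite{BEH,BHSTW} require an Ahlfors--David regular Dirichlet part and local uniformity near the Neumann part. (The earlier preprint \cite{BO} announces arbitrary domains; we make no use of it.)

On manifolds, the estimate is known in the compact case \cite{AKM}, on submanifolds with bounded second fundamental form \cite{Mo}, under lower bounds for the Ricci curvature and the injectivity radius \cite{BM,AMR}, and on Lie groups \cite{BEM}. These proofs use a Poincar\'e inequality and good local frames to compare a gradient with its averages. Neither is available under $(D)$ and $(UE)$ alone. We show that the estimate nevertheless holds there.

We now describe our results. Let $\Omega\subset M$ be open and let $E$ be a Hermitian bundle of rank $N$ over $\Omega$. Let $\nabla$ be a metric connection on $E$ with locally square integrable coefficients, and $V\ge0$ a locally integrable field of Hermitian endomorphisms of $E$. Put
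\[
Su=(\nabla u,V^{1/2}u),\qquad L=S^*AS,
\]
where $A$ is a measurable field of endomorphisms of $E'=(T^*\Omega\otimes E)\oplus E$ with
\begin{equation}\label{ell}
|A\zeta|\le\Lambda|\zeta|,\qquad \re\langle A\zeta,\zeta\rangle\ge\lambda|\zeta|^2\qquad(0<\lambda\le\Lambda).
\end{equation}
For block diagonal $A$ this reads $L=\nabla^*A_1\nabla+V^{1/2}A_2V^{1/2}$. The boundary conditions are fixed by the form domain $\V$ (see section 3).

\begin{thm}\label{T1}
Let $M$ be a complete non-compact Riemannian manifold satisfying $(D)$ and $(UE)$. Let $\Omega\subset M$ be any open set, possibly $M$, and give $L$ Dirichlet conditions. Then $\mathcal D(L^{1/2})=\V$ and
\begin{equation}\label{kato}
\|L^{1/2}u\|_2\simeq\|\nabla u\|_2+\|V^{1/2}u\|_2,\qquad u\in\V.
\end{equation}
The constants depend only on $N,\lambda,\Lambda$ and the constants in $(D)$ and $(UE)$.
\end{thm}

This is a special case of the next theorem, in which $r_0\in(0,\infty]$. Admissible spaces and the scale invariant Sobolev inequality $(S)$ are defined in section 3.

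\begin{thm}\label{T2}
Let $M$ be a complete Riemannian manifold and $\V$ an admissible form domain. Assume $(D)$ and $(S)$ up to the scale $r_0$. Then $\mathcal D(L^{1/2})=\V$ and
\[
\|L^{1/2}u\|_2+r_0^{-1}\|u\|_2\simeq\|Su\|_2+r_0^{-1}\|u\|_2,\qquad u\in\V.
\]
The constants depend only on $N,\lambda,\Lambda$ and the constants in $(D)$ and $(S)$.
\end{thm}

A few comments are in order.
\begin{itemize}
\item[1.] A connected sum of copies of $\mathbb R^n$ satisfies $(D)$ and $(UE)$ but not the Poincar\'e inequality (see \cite{CD}).
\item[2.] The curvature of $\nabla$ plays no role, so arbitrary magnetic and Yang--Mills fields are allowed. The constants do not depend on $\Omega$, $\nabla$ or $V$.
\item[3.] We do not use the Euclidean theorem of \cite{AHLMT}, and so obtain a new proof of it. We do need the pointwise ellipticity \eqref{ell}; a G\aa rding inequality alone is not treated.
\end{itemize}

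Here are three applications.

\begin{cor}
Let $M$ be complete and non-compact, with Ricci curvature bounded below. Then $\mathcal D(L^{1/2})=\V$ for Dirichlet conditions on any open set and any bundle. If the Ricci curvature is non-negative, \eqref{kato} holds.
\end{cor}
\begin{proof}
By \cite[Chapter 5]{SC} and \eqref{dia} below, $(D)$ and $(S)$ hold with $r_0=1$ in the first case and $r_0=\infty$ in the second.
\end{proof}

\begin{cor}
Let $\Omega\subset\mathbb R^n$ be open and $\V$ admissible. Then $\mathcal D(L^{1/2})=\V$ if $n\ge3$ and $\V\subset L^{2n/(n-2)}$. The same holds if $n\ge2$ and $\Omega$ is a bounded John domain, for Neumann conditions or for mixed conditions with any closed Dirichlet part.
\end{cor}
\begin{proof}
For $u\in\V$ we have $\|u\|_{p^*}\lesssim\|Su\|_p+\|u\|_p$, where $p^*=np/(n-p)>2$. In the first case $p=2$. In the second, take $\frac{2n}{n+2}<p<2$ and use \cite{Bo} and \eqref{dia}. If $u$ vanishes outside a small ball, the last term is absorbed, and H\"older's inequality gives $(S)$.
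\end{proof}

\begin{cor}
In the setting of Theorem \ref{T1}, if $A$ and $A'$ satisfy \eqref{ell}, then $\|L_A^{1/2}u-L_{A'}^{1/2}u\|_2\lesssim\|A-A'\|_\infty\|Su\|_2$.
\end{cor}
\begin{proof}
We may assume $0<\|A-A'\|_\infty<\lambda/4$. For $|z|<\lambda/(2\|A-A'\|_\infty)$, the operators $L_z$ with coefficients $A+z(A'-A)$ satisfy \eqref{kato} uniformly. The integrals $\frac2\pi\int_\eps^{1/\eps}L_z(1+t^2L_z)^{-1}u\,dt$ are holomorphic in $z$, are bounded by $C\|Su\|_2$, and tend to $L_z^{1/2}u$. Apply the Schwarz lemma.
\end{proof}

The method also gives quadratic estimates for first order operators.

\begin{thm}\label{T3}
Let $M$ be as in Theorem \ref{T1}. Let $D$ be a symmetric first order differential operator on a Hermitian bundle $E$ over $M$, with smooth coefficients. Assume that $D^2=\nabla^*\nabla+V$ for a smooth metric connection $\nabla$ and some $V\ge0$. If $A$ is a measurable field of endomorphisms of $E$ satisfying \eqref{ell}, then
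\begin{equation}\label{quad}
\int_0^\infty\|tDA(1+t^2(DA)^2)^{-1}f\|_2^2\,\frac{dt}t\lesssim\|f\|_2^2,
\end{equation}
and $DA$ has a bounded holomorphic functional calculus on a bisector.
\end{thm}

This covers $d+d^*$ when the curvature operator is non-negative, and the spin Dirac operator when the Ricci curvature is non-negative, with no condition on the injectivity radius.

The proofs rest on four ingredients:
\begin{itemize}
\item a family of \emph{orthogonal} martingales, depending on a real parameter, built from the local solutions of $L$ and of $S^*S$;
\item a compactness property of harmonic sections whose gradient is bounded only in $L^1$, obtained from the Borsuk--Ulam theorem;
\item a Bellman function, which shows that sufficiently many of these martingales are linearly dependent on each ball, up to square summable errors;
\item a rational interpolation, which turns this dependence into an estimate for the \emph{non-orthogonal} martingale formed by the solutions of $L$.
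\end{itemize}
Martingales adapted to an accretive function go back to Coifman--Jones--Semmes \cite{CJS}. The idea of recovering an estimate from a one-parameter family through rational dependence on the parameter comes from Culiuc--Treil \cite{CT}. The dimension count is in the spirit of Colding--Minicozzi \cite{CM} and Cheeger \cite{Ch}, and the truncations of section 4.2 follow De Giorgi and Boccardo--Gallou\"et \cite{BG}.

The paper is arranged as follows. Section 2 contains the geometric hypotheses and two algebraic lemmas, and section 3 defines $L$. In section 4 we prove the compactness property and construct the martingales. Their linear dependence is established in section 5. Theorems \ref{T1} and \ref{T2} are proved in section 6, and Theorem \ref{T3} in section 7.

\section{Preliminaries}
Throughout, $M$ is a complete connected Riemannian manifold with measure $\mu$. Balls are open, $r(B)$ is the radius of $B$, and $sB$ is the concentric ball of radius $s\,r(B)$. We write $\av_Qf=\mu(Q)^{-1}\int_Qf\,d\mu$ and $\|f\|_Q=\|f\|_{L^2(Q)}$. Sections over $\Omega$ are extended by $0$. Implicit constants depend only on the quantities listed in Theorem \ref{T2}.

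\subsection{The doubling property and the heat kernel bound}
\begin{dfn}
The manifold $M$ satisfies $(D)$ up to the scale $r_0$ if
\begin{equation*}\tag{$D$}
\mu(2B)\le C\mu(B)\qquad\text{whenever } r(B)<r_0.
\end{equation*}
When no scale is mentioned, $r_0=\infty$. It satisfies $(UE)$ if the heat kernel of the Laplace--Beltrami operator obeys
\begin{equation*}\tag{$UE$}
p_t(x,x)\le C/\mu(B(x,\sqrt t)),\qquad x\in M,\ t>0.
\end{equation*}
\end{dfn}

\begin{prop}[\cite{Gr}, \cite{BCLS}]\label{FK}
If $M$ is non-compact and satisfies $(D)$ and $(UE)$, there is $q>2$ such that
\[
(\av_B|f|^q)^{1/q}\le Cr(B)(\av_B|df|^2)^{1/2}
\]
for every ball $B$ and every $f\in W^{1,2}(M)$ vanishing outside $B$.
\end{prop}

\subsection{Nested partitions}
Assume $(D)$ up to the scale $r_0$. Fix an integer $k_0$ with $2^{k_0}\le c_0r_0$, where $c_0>0$ is small in terms of the doubling constant. For $k\le k_0$ let $\Xi_k$ be a maximal $2^k$-separated subset of $M$, and set
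\[
\mathcal B=\{B(x,5\cdot2^k):\ k\le k_0,\ x\in\Xi_k\}.
\]

\begin{lem}\label{part}
Let $x_0\in\Xi_{k_0}$ and $B_*=B(x_0,700\cdot2^{k_0})$. The balls of $\mathcal B$ centered in $B(x_0,2^{k_0})$ split into a bounded number of classes. For each class there are finite Borel partitions $\Pa_0,\Pa_1,\dots$ of $B_*$, each refining the previous one, and numbers $\ell_n=\ell_0\gamma^n<r_0/2$, with the following properties. Here $\gamma<1$ depends only on the doubling constant.
\begin{itemize}
\item[1.] The members of $\Pa_n$ have diameter at most $\ell_n$.
\item[2.] To each $B$ of the class correspond an index $n$ with $\ell_n\simeq r(B)$, and sets $Q_B\in\Pa_{n-1}$, $R_B\in\Pa_n$, such that
\[
B\subset R_B\subset 2B,\qquad 128B\subset Q_B.
\]
\item[3.] Distinct balls have distinct $Q_B$.
\end{itemize}
\end{lem}
We call the members of the partitions \emph{cells}. They are labelled by their generation, and null cells are discarded.

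\begin{proof}
The metric space $B_*$ is geometrically doubling. By Hyt\"onen--Kairema \cite[section 4]{HK} it carries a bounded number of dyadic systems. Each is a nested sequence of Borel partitions into cubes, those of generation $j$ having diameter at most $C\theta^j$, with $\theta<1$. Moreover, every ball of radius $r$ lies in a cube of one of the systems with $\theta^j\simeq r$.

Choose such a cube $Q_B\supset128B$, of generation $j(B)$. Fix $m$ so that the cubes of generation $j(B)+m$ have diameter less than $r(B)$. By doubling, $B\mapsto Q_B$ is boundedly many-to-one. We can therefore form a bounded number of classes in which the system is fixed, $j(B)$ is fixed modulo $m$, and item 3 holds.

In a class, let $j_0$ be the least value of $j(B)$, and let $\Pa_{2i}$ consist of the cubes of generation $j_0+mi$. If $Q_B\in\Pa_{2i}$, let $R_B$ be the union of the members of $\Pa_{2i+2}$ that meet $B$. Obtain $\Pa_{2i+1}$ from $\Pa_{2i}$ by cutting each such $Q_B$ into $R_B$ and $Q_B\setminus R_B$. Take $\gamma=\theta^{m/2}$.
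\end{proof}

\subsection{Two algebraic lemmas}
\begin{lem}\label{pivot}
Linearly independent vectors $y_1,\dots,y_d$ in a Hilbert space can be renumbered so that their Gram--Schmidt vectors $g_k=y_k+\sum_{j<k}a_{kj}y_j$ satisfy $|a_{kj}|\le2^d$.
\end{lem}
\begin{proof}
At each step choose the vector farthest from the span of those already chosen. Then $y_k=g_k+\sum_{j<k}m_{kj}g_j$ with $|m_{kj}|\le1$. Invert this triangular system.
\end{proof}

From now on $c_j=1/(2j)$ and $\varphi_j(\tau)=(1-c_j^2\tau)^{-1}$.

\begin{lem}\label{rat}
Let $d\ge1$ and $0<\kappa\le1$. There is $C=C(d,\kappa)$ such that for every unit vector $a\in\mathbb C^d$ one can find $\alpha\in\mathbb C^d$ with $|\alpha|\le C$ and
\[
\Big|\frac1\tau-\sum_{j=1}^d\alpha_j\varphi_j(\tau)\Big|\le C\,\Big|\sum_{j=1}^da_j\varphi_j(\tau)\Big|,\qquad \kappa^2\le\tau\le1.
\]
\end{lem}
\begin{proof}
Put $\Pi(\tau)=\prod_{j\le d}(1-c_j^2\tau)$, so that $\Pi\simeq1$ on $[0,1]$. The map $a\mapsto p=\Pi\sum a_j\varphi_j$ is an isomorphism onto the polynomials of degree less than $d$. Hence $\max_{|z|\le1}|p|\simeq1$ when $|a|=1$.

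Let $p_1$ be the monic polynomial whose roots are the roots of $p$ in the annulus $\kappa^2/2\le|z|\le2$, with multiplicity. Any other root $z$ satisfies $|\tau-z|\gtrsim1+|z|$ on $[\kappa^2,1]$. It follows that $|p/p_1|\gtrsim\max_{|z|\le1}|p|$, and so $|p_1|\lesssim|p|$ on this interval. The polynomial
\[
\pi(\tau)=\frac{\Pi(\tau)-p_1(\tau)/p_1(0)}{\tau}
\]
has degree less than $d$ and bounded coefficients, and $\Pi/\tau-\pi=p_1/(p_1(0)\tau)$. Define $\alpha$ by $\pi=\Pi\sum\alpha_j\varphi_j$.
\end{proof}

\section{Definition of the Schr\"odinger operator}
Let $\W$ be the Hilbert space of $u\in L^2(\Omega;E)$ with $Su\in L^2(\Omega;E')$. Its elements belong to $W^{1,1}_{loc}(\Omega)$. Consequently, for $u\in\W$ and $\chi$ bounded and Lipschitz on $M$,
\begin{equation}\label{leib}
Su=0\ \text{ a.e. on }\{u=0\},\qquad S(\chi u)=\chi Su+[S,\chi]u,
\end{equation}
where $[S,\chi]u=(d\chi\otimes u,0)$. For $s>0$ put $T_su=\min(1,s/|u|)\,u$. Since $\nabla$ is metric, the chain rule gives
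\begin{equation}\label{dia}
\big|d|u|\big|\le|Su|,\qquad |ST_su|^2\le\re\langle Su,ST_su\rangle\quad\text{a.e.}
\end{equation}
Indeed, on $\{|u|>s\}$, $ST_su$ equals $s/|u|$ times the real orthogonal projection of $Su$ that removes the radial part $(d|u|\otimes u/|u|,0)$.

\begin{dfn}
A closed subspace $\V\subset\W$ is \emph{admissible} if it contains $C_0^\infty(\Omega;E)$ and is stable under the maps $T_s$ and under multiplication by bounded Lipschitz functions on $M$.
\end{dfn}

The usual examples are $\W$ (Neumann conditions), the closure of $C_0^\infty(\Omega;E)$ (Dirichlet conditions), and the closure of the sections vanishing near a closed part of $\partial\Omega$ (mixed conditions).

Fix an admissible $\V$. For a Borel set $Q\subset M$, let $\V(Q)$ be the space of $u\in\V$ that vanish a.e.\ outside $Q$. We say that $(S)$ holds up to the scale $r_0$ if, for some $q>2$,
\begin{equation*}\tag{$S$}
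(\av_B|u|^q)^{1/q}\le Cr(B)(\av_B|Su|^2)^{1/2},\qquad u\in\V(B),\ r(B)<r_0.
\end{equation*}
We assume $(D)$ and $(S)$ up to the scale $r_0$ until the end of section 6. In particular
\begin{equation}\label{fried}
\|u\|_2\lesssim\ell\,\|Su\|_2,\qquad u\in\V(Q),\ \operatorname{diam}Q\le\ell<r_0/2.
\end{equation}

Let $L$ be the maximal accretive operator on $L^2(\Omega;E)$ associated with the form $\langle ASu,Sv\rangle$ on $\V$, and put $J_t=(1+t^2L)^{-1}$. The operators $J_t$ and $tJ_tS^*$ are uniformly bounded. By McIntosh's theorem (\cite{Mc}, \cite[Chapter 7]{Ha}),
\begin{equation}\label{mc}
\|L^{1/2}u\|_2^2\simeq\int_0^\infty\|u-J_tu\|_2^2\,\frac{dt}{t^3},
\end{equation}
and the integral is finite exactly when $u\in\mathcal D(L^{1/2})$.

A section $v\in\V$ is \emph{$L$-harmonic} in $Q$ if $\langle ASv,S\psi\rangle=0$ for all $\psi\in\V(Q)$. It is \emph{harmonic} in $Q$ if this holds with $A=I$. Taking $\psi=\chi^2v$, with $\chi$ real, Lipschitz and zero outside $Q$, gives the Caccioppoli inequality
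\begin{equation}\label{cacc}
\|\chi Sv\|_2+\|S(\chi v)\|_2\lesssim\big\|\,|d\chi|\,v\big\|_2.
\end{equation}

\section{Principal tools}
In sections 4.1 and 4.2, $B$ is a ball of radius $r<r_0$. In the proofs we rescale the metric, $S$ and $\mu$ so that $r=1$ and $\mu(B)=1$.

\subsection{Estimates for harmonic sections}
The three lemmas of this subsection are classical in nature.

\begin{lem}\label{rh}
If $h$ is harmonic in $B$, then $(\av_{B/2}|h|^2)^{1/2}\lesssim(\av_B|h|^{1/2})^2$.
\end{lem}
\begin{proof}
For $\frac12\le s<s'\le\frac34$, $(S)$, \eqref{cacc} and the inequalities of H\"older and Young give, for some $\sigma>0$,
\[
\|h\|_{L^q(sB)}\le\frac{C}{s'-s}\|h\|_{s'B}\le\frac12\|h\|_{L^q(s'B)}+\frac{C}{(s'-s)^\sigma}\|h\|_{L^{1/2}(B)}.
\]
The first term on the right is absorbed by the usual iteration over the radii.
\end{proof}

\begin{lem}\label{rel}
For $\eps>0$ there is a subspace $\E\subset L^2(B;E)$, of dimension at most $n_1(\eps)$, such that $\|u\|_2\le\eps r\|Su\|_2$ for all $u\in\V(B)$ orthogonal to $\E$.
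\end{lem}
\begin{proof}
Let $H$ be the self-adjoint operator on $L^2(B\cap\Omega;E)$ given by the form $\|Su\|_2^2$ on $\V(B)$. By \eqref{dia} and the Beurling--Deny criterion, $e^{-tH}$ is contractive on $L^\infty$ and on $L^1$. Nash's argument and $(S)$ then give $\|e^{-tH}\|_{2\to\infty}\le Ct^{-\sigma}$ for some $\sigma>0$ (see \cite[Chapters 2 and 6]{Ou}).

Let $\E$ be the spectral subspace of $H$ for $[0,\eps^{-2}]$. Its elements satisfy $\|v\|_\infty\le C_\eps\|v\|_2$. Hence an orthonormal family in $\E$ satisfies $\sum|v_i|^2\le NC_\eps^2$ a.e., and integration gives $\dim\E\le NC_\eps^2$.
\end{proof}

\begin{lem}\label{hrel}
Let $\eps>0$, and let $(h_i)$ be a finite family of sections harmonic in $B$ with $\av_B|h_i|^2\le1$. There are sections $e_i$, lying in a space of dimension at most $n_2(\eps)$, such that
\[
\av_{B/4}\big(|h_i-e_i|^2+r^2|S(h_i-e_i)|^2\big)\le\eps^2.
\]
\end{lem}
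\begin{proof}
Give the span of the restrictions $h_i|_B$ the norm of $L^2(B)$. Let $\chi$ be a cutoff equal to $1$ on $\frac12B$ and zero outside $B$, and take $\E$ from Lemma \ref{rel}. The condition $\chi h\perp\E$ defines a subspace of codimension at most $n_1(\eps)$. On it, \eqref{cacc} gives first $\|h\|_{B/2}\lesssim\eps\|h\|_B$ and then $\|Sh\|_{B/4}\lesssim\eps\|h\|_B$. Let $e_i$ be the component of $h_i$ orthogonal to this subspace, and adjust $\eps$.
\end{proof}

\subsection{Compactness under an $L^1$ bound on the gradient}
Without a Poincar\'e inequality, the energy of a harmonic section can concentrate in a narrow neck, so that $\av_B|Sh|$ does not control $Sh$ in $L^2$. The next result says that this happens in only a bounded number of directions. It is essential that $n(\eps)$ does not depend on the size of the family.

\begin{prop}\label{comp}
Let $\eps>0$, and let $(h_i)$ be a finite family of sections harmonic in $B$ with $\av_B|Sh_i|\le1$. There is a subspace $\E\subset L^2(\frac1{64}B;E')$, of dimension at most $n(\eps)$, such that
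\[
\dist_{L^2(B/64)}(Sh_i,\E)\le\eps\,\mu(B)^{1/2}\qquad\text{for all }i.
\]
\end{prop}
\begin{proof}
\emph{Step 1: truncations.} Let $h$ be harmonic in $B$ with $\int_B|Sh|\le1$. Test the equation with $\chi T_sh$, where the cutoff $\chi\ge0$ equals $1$ on $\frac12B$ and vanishes outside $B$. By \eqref{dia},
\begin{equation}\label{tr}
\int_{B/2}|ST_sh|^2\le s\int|d\chi|\,|Sh|\lesssim s,\qquad s>0.
\end{equation}

\emph{Step 2: there is $\eta\in(0,1)$ such that, for $h$ as in Step 1,}
\begin{equation}\label{small}
\mu\big(\tfrac14B\cap\{|h|>1\}\big)\le\eta\quad\Longrightarrow\quad\|h\|_{B/16}\lesssim1.
\end{equation}
Put $\nu=1-2/q$ and fix $b\ge2$ with $b^\nu\ge4$. For $j\ge0$ set
\[
s_j=b^j/\eta,\qquad B_j=\tfrac18(1+2^{-j})B,\qquad m_j=\mu(B_j\cap\{|h|>s_j\}).
\]
The section $w_j=(T_{2s_j}h-T_{s_j}h)/s_j$ satisfies $|w_j|\le1$. It vanishes where $|h|\le s_j$ and has length $1$ where $|h|>s_{j+1}$. By \eqref{tr}, $\|Sw_j\|_{B/2}^2\lesssim1/s_j$. Take a cutoff $\chi_j$ equal to $1$ on $B_{j+1}$ and zero outside $B_j$, with $|d\chi_j|\lesssim2^j$. H\"older's inequality and $(S)$ give
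\[
m_{j+1}\le\|\chi_jw_j\|_2^2\le C_1m_j^\nu\big(\eta b^{-j}+4^jm_j\big).
\]
Choose $\eta$ with $2C_1\eta^\nu\le1/b$. If $m_0\le\eta$, induction yields $m_j\le\eta b^{-j}$ for all $j$. Thus $\mu(\frac18B\cap\{|h|>s\})\lesssim1/s$, so $\int_{B/8}|h|^{1/2}\lesssim1$. Lemma \ref{rh} now gives \eqref{small}.

\emph{Step 3: there is $n_0$ such that any $n_0+1$ members of the family have a combination $h^z=\sum z_ih_i$ with $\sum|z_i|=1$ and $\|h^z\|_{B/16}\lesssim1$.}

Let $\chi$ be a cutoff equal to $1$ on $\frac14B$ and zero outside $\frac12B$. If $\sum|z_i|=1$, then \eqref{tr} applies to $h^z$ and gives $\|S(\chi T_1h^z)\|_2\le C_2$. Apply Lemma \ref{rel} with $\eps=\eta^{1/2}/C_2$. Let $n_0=n_1(\eps)$, and let $P$ be the orthogonal projection onto the subspace obtained.

The map $z\mapsto P(\chi T_1h^z)$ is continuous and odd. It sends a sphere of real dimension $2n_0+1$ into a space of real dimension at most $2n_0$. By the Borsuk--Ulam theorem it vanishes at some $z$. For this $z$ we have $\|\chi T_1h^z\|_2^2\le\eta$, and \eqref{small} applies.

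\emph{Step 4: conclusion.} We claim that all the $h_i$ lie within a bounded distance, in $L^2(\frac1{16}B)$, of the span of at most $n_0$ of them. This is clear if they span a space of dimension at most $n_0$ there. Otherwise choose $n_0$ of them spanning a parallelepiped of maximal volume $v>0$, and adjoin any other member $h$. By Step 3, one of these $n_0+1$ vectors is at distance at most $C(n_0+1)$ from the span of the others. Their volume is therefore at most $C(n_0+1)v$. It also equals $v$ times the distance from $h$ to the chosen span, which proves the claim.

Subtracting elements of that span leaves harmonic sections bounded in $L^2(\frac1{16}B)$. Apply Lemma \ref{hrel} to them on $\frac1{16}B$.
\end{proof}

\subsection{A family of orthogonal martingales}
Fix $u\in\V$ and a class from Lemma \ref{part}, with its partitions. For a cell $Q$, let $\mathcal U(Q)$ be the closure in $L^2(Q;E')$ of $\{Sv|_Q:v\in\V\}$. By \eqref{leib} and \eqref{fried}, $S\V(Q)$ is a closed subspace of it. Set
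\[
\F(Q)=\{Z\in\mathcal U(Q):AZ\perp S\V(Q)\},\qquad \G(Q)=\{Z\in\mathcal U(Q):Z\perp S\V(Q)\}.
\]
If $R\subset Q$, restriction to $R$ maps $\F(Q)$ into $\F(R)$ and $\G(Q)$ into $\G(R)$. Projecting the fields $Sv|_Q$ onto $\G(Q)$ shows that the fields $Sh|_Q$, with $h$ harmonic in $Q$, are dense in $\G(Q)$.

By the Lax--Milgram lemma, $\mathcal U(Q)$ is the direct sum of $\F(Q)$ and $S\V(Q)$. So there is a unique $w_Q\in\V(Q)$ for which $u-w_Q$ is $L$-harmonic in $Q$, and $\|Sw_Q\|_2\lesssim\|Su\|_Q$. The field
\[
b_Q=S(u-w_Q)|_Q\in\F(Q)
\]
is the object we have to control.

Let $f_Q$ be the orthogonal projection of $Su|_Q$ onto $\G(Q)$. Let $G_Q:\F(Q)\to\G(Q)$ be the restriction of the same projection. It is bijective, and $G_Qb_Q=f_Q$. For $Z\in\F(Q)$ we have $Z-G_QZ\in S\V(Q)$, hence
\[
\lambda\|Z\|_Q^2\le\re\langle AZ,G_QZ\rangle\le\Lambda\|Z\|_Q\|G_QZ\|_Q.
\]
With $\kappa=\lambda/\Lambda$, the self-adjoint operator $\Gamma_Q=G_QG_Q^*$ thus has its spectrum in $[\kappa^2,1]$, and
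\begin{equation}\label{b}
b_Q=G_Q^*\Gamma_Q^{-1}f_Q.
\end{equation}

Fix an integer $d$, to be chosen in section 5. For $Y=(\xi^j,\zeta^j)_{1\le j\le d}$, with entries in $L^2(Q;E')$, put
\[
\|Y\|_{*,Q}^2=\sum_{j=1}^d\int_Q\big(|\xi^j|^2+|\zeta^j|^2+2c_j\re\langle\xi^j,\zeta^j\rangle\big)\,d\mu .
\]
This is a Hilbert norm, and its square lies between $\frac12$ and $\frac32$ times the usual one. For $a\in\mathbb C^d$ we abbreviate
\[
aY=\sum_{j=1}^da_j\zeta^j .
\]
Let $\N(Q)=(\F(Q)\times\G(Q))^d$. Let $X_Q=(x_Q^j,y_Q^j)_j$ be the orthogonal projection onto $\N(Q)$, for this norm, of
\[
X=\big((1-c_j^2)^{-1}(-c_jSu,\,Su)\big)_j.
\]
The scalar product of $X$ with $Y$ is $\sum_j\langle Su,\zeta^j\rangle$. The equations of the projection are therefore $x_Q^j+c_jG_Q^*y_Q^j=0$ and $y_Q^j+c_jG_Qx_Q^j=f_Q$, that is,
\begin{equation}\label{xy}
y_Q^j=\varphi_j(\Gamma_Q)f_Q,\qquad x_Q^j=-c_jG_Q^*\varphi_j(\Gamma_Q)f_Q.
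\end{equation}

We write $R\prec Q$ when $R\subset Q$ is a cell of the next generation, and set
\[
\delta_Q^2=\sum_{R\prec Q}\|X_R-X_Q\|_{*,R}^2.
\]
The spaces $\bigoplus_{Q\in\Pa_n}\N(Q)$ increase with $n$, so the increments of the projections are orthogonal. Hence
\begin{gather}
\sum_Q\delta_Q^2\le\|X\|_{*,B_*}^2\lesssim_d\|Su\|_{B_*}^2,\label{sum}\\
\sum_{R\prec Q}\|X_R-Y\|_{*,R}^2=\|X_Q-Y\|_{*,Q}^2+\delta_Q^2,\qquad Y\in\N(Q).\label{pyth}
\end{gather}

\begin{lem}\label{inter}
For each unit vector $a\in\mathbb C^d$ there is $\alpha\in\mathbb C^d$, with $|\alpha|\lesssim_d1$, such that for every cell $Q$
\[
\Big\|b_Q-\sum_j\alpha_jx_Q^j\Big\|_Q\lesssim_d\|aX_Q\|_Q.
\]
\end{lem}
\begin{proof}
Apply Lemma \ref{rat} and the spectral theorem to $\Gamma_Q$. Then use \eqref{b}, \eqref{xy} and $\|G_Q^*\|\le1$, and replace $\alpha_j$ by $-\alpha_j/c_j$.
\end{proof}

Note that $\alpha$ depends on $a$ but not on $Q$.

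\section{Linear dependence of the martingales}
Let $B$ belong to the class, and write $Q=Q_B$, $R=R_B$. Then $R\subset2B$, $128B\subset Q$ and $\mu(R)\simeq\mu(Q)\simeq\mu(B)$. Proposition \ref{comp} on $128B$, together with the density of the fields $Sh$ in $\G(Q)$, provides an integer $N_0$, independent of $d$, with the following property.
\begin{itemize}
\item[$(C)$] For any finite family of fields $Z_k\in\G(Q)$ with $\mu(R)^{1/2}\av_Q|Z_k|\le3$, there is a subspace of $L^2(R;E')$, of dimension at most $N_0$, whose distance to each $Z_k|_R$ is at most $\frac14$.
\end{itemize}
We choose $d=64N_0+1$. From now on the constants may depend on $d$.

\begin{prop}\label{dep}
For $B$ in the class put $\sigma_B=\min_{|a|=1}\|aX_{R_B}\|_{R_B}$. Then
\[
\sum_B\sigma_B^2\lesssim\|Su\|_{B_*}^2.
\]
\end{prop}
\begin{proof}
\emph{Step 1: the Bellman functions.} For $I\subset\{1,\dots,d\}$ and $k\notin I$, let $\mathcal C(I,k)$ be the set of $a\in\mathbb C^d$ with $a_k=1$, $|a_j|\le2^d$ for $j\in I$, and $a_j=0$ for the other $j$. Fix one such set $\mathcal C$, and put $K=24d\,4^d$. For a cell $Q$, $a\in\mathcal C$ and $Y\in\N(Q)$, define
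\begin{align*}
\Phi_Q(a,Y)&=2\|aY\|_Q^2-\mu(Q)(\av_Q|aY|)^2+K\|X_Q-Y\|_{*,Q}^2,\\
\Theta(Q)&=\inf\{\Phi_Q(a,Y):a\in\mathcal C,\ Y\in\N(Q)\}.
\end{align*}
The Cauchy--Schwarz inequality and the choice $Y=X_Q$ give
\begin{equation}\label{two}
\Phi_Q(a,Y)\ge\|aY\|_Q^2+K\|X_Q-Y\|_{*,Q}^2,\qquad 0\le\Theta(Q)\le2\min_{a\in\mathcal C}\|aX_Q\|_Q^2.
\end{equation}
A pair $(a,Y)$ admissible for $Q$ restricts to an admissible pair for each $R\prec Q$. By \eqref{pyth},
\begin{equation}\label{bell}
\sum_{R\prec Q}\Big(\Phi_R(a,Y)+\mu(R)\big(\av_R|aY|-\av_Q|aY|\big)^2\Big)=\Phi_Q(a,Y)+K\delta_Q^2.
\end{equation}
Hence the defect
\[
\eps(Q,\mathcal C)=\Theta(Q)+K\delta_Q^2-\sum_{R\prec Q}\Theta(R)
\]
is non-negative. Summing over the generations, the terms $\Theta$ telescope. So \eqref{two} and \eqref{sum} give
\begin{equation}\label{def}
\sum_Q\eps(Q,\mathcal C)\le\sum_{Q\in\Pa_0}\Theta(Q)+K\sum_Q\delta_Q^2\lesssim\|Su\|_{B_*}^2.
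\end{equation}
The number of sets $\mathcal C$ is at most $d2^d$, and the cells $Q_B$ are distinct. It is therefore enough to prove
\begin{equation}\label{goal}
\sigma_B^2\le\max_{\mathcal C}\eps(Q_B,\mathcal C).
\end{equation}

\emph{Step 2: proof of \eqref{goal}.} Suppose that it fails, and write $Q=Q_B$, $R=R_B$, $\sigma=\sigma_B$. Then $\sigma>0$, so $y_R^1,\dots,y_R^d$ are linearly independent in $L^2(R)$. Renumber them as in Lemma \ref{pivot}, and let $g_1,\dots,g_d$ be the orthogonal vectors obtained. Each $g_k$ has the form $a'X_R$ with $a'$ in $\mathcal C_k=\mathcal C(\{1,\dots,k-1\},k)$. As $|a'|\ge1$, we have $\|g_k\|_R\ge\sigma$.

Fix $k$ and use the function $\Theta$ attached to $\mathcal C_k$. Since $\eps(Q,\mathcal C_k)<\sigma^2$, we can choose $a\in\mathcal C_k$ and $Y\in\N(Q)$ with
\[
\Phi_Q(a,Y)-\Theta(Q)+\eps(Q,\mathcal C_k)\le\sigma^2.
\]
Subtract $\sum_{R'\prec Q}\Theta(R')$ from both sides of \eqref{bell}. Every summand on the left is then non-negative, and we keep only the one corresponding to $R$:
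\[
\Phi_R(a,Y)-\Theta(R)+\mu(R)\big(\av_R|aY|-\av_Q|aY|\big)^2\le\sigma^2\le\|g_k\|_R^2.
\]
By \eqref{two}, $\Theta(R)\le2\|g_k\|_R^2$. Thus $\Phi_R(a,Y)\le3\|g_k\|_R^2$, and the field $Z_k=aY/\|g_k\|_R\in\G(Q)$ satisfies
\begin{equation}\label{Z}
\|Z_k\|_R\le2,\qquad \mu(R)^{1/2}\av_Q|Z_k|\le\|Z_k\|_R+1\le3.
\end{equation}
Moreover, since $|a|^2\le d4^d$,
\[
\|aX_R-aY\|_R^2\le2|a|^2\|X_R-Y\|_{*,R}^2\le\frac{6d\,4^d}{K}\|g_k\|_R^2=\frac14\|g_k\|_R^2.
\]
Now $aX_R-g_k$ lies in the span of $y_R^1,\dots,y_R^{k-1}$, which is orthogonal to $g_k$. With $\hat g_k=g_k/\|g_k\|_R$, it follows that
\[
|\langle Z_k,\hat g_k\rangle_{L^2(R)}|\ge\tfrac12.
\]

By \eqref{Z}, property $(C)$ applies to $Z_1,\dots,Z_d$. Let $P$ be the orthogonal projection onto the subspace that it provides. Then
\[
\tfrac12\le|\langle Z_k,P\hat g_k\rangle|+\|Z_k-PZ_k\|_R\le2\|P\hat g_k\|_R+\tfrac14,
\]
so $\|P\hat g_k\|_R\ge\frac18$ for every $k$. The $\hat g_k$ are orthonormal, whence
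\[
\frac d{64}\le\sum_k\|P\hat g_k\|_R^2\le N_0.
\]
This contradicts the choice of $d$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}
\subsection{Local approximation by solutions}
\begin{prop}\label{loc}
Let $u\in\V$. For every $B\in\mathcal B$ there is $w_B\in\V$ such that $u-w_B$ is $L$-harmonic in $B$, and
\[
\sum_{B\in\mathcal B}r(B)^{-2}\|w_B\|_2^2\lesssim\|Su\|_2^2.
\]
The constant does not depend on $k_0$.
\end{prop}
\begin{proof}
The balls $B_*$, for $x_0\in\Xi_{k_0}$, have bounded overlap. So it suffices to bound the sum over one class by $\|Su\|_{B_*}^2$. For $B$ in the class, let $R=R_B\in\Pa_n$ and take $w_B=w_R$. As $B\subset R$, the section $u-w_B$ is $L$-harmonic in $B$.

For $l\ge0$, define $X^{(l)}$, $b^{(l)}$ and $w^{(l)}$ on $R$ to be equal to $X_Q$, $b_Q$ and $w_Q$ on each cell $Q\in\Pa_{n+l}$ contained in $R$. Orthogonality gives
\[
\|X^{(l)}-X^{(0)}\|_{*,R}^2=\Delta_l(B)^2,\qquad\text{where}\quad\Delta_l(B)^2=\sum_{i<l}\ \sum_{Q\in\Pa_{n+i},\,Q\subset R}\delta_Q^2.
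\]
Choose a unit vector $a$ with $\|aX_R\|_R=\sigma_B$, and take $\alpha$ from Lemma \ref{inter}. Applying that lemma on all the cells of generation $n+l$ in $R$, with the same $a$ and $\alpha$, we get
\[
\Big\|b^{(l)}-\sum_j\alpha_jx^{j,(l)}\Big\|_R\lesssim\|aX^{(l)}\|_R\lesssim\sigma_B+\Delta_l(B).
\]
Here $x^{j,(l)}$ denotes the corresponding component of $X^{(l)}$. Comparing the steps $l$ and $l+1$,
\begin{equation}\label{incr}
\|b^{(l+1)}-b^{(l)}\|_R\lesssim\sigma_B+\Delta_{l+1}(B).
\end{equation}

The restriction of $w^{(l)}-w^{(l+1)}$ to a cell $Q\in\Pa_{n+l}$ belongs to $\V(Q)$, and $S(w^{(l)}-w^{(l+1)})=b^{(l+1)}-b^{(l)}$. By \eqref{fried}, then,
\[
\|w^{(l)}-w^{(l+1)}\|_2\lesssim r(B)\gamma^l\|b^{(l+1)}-b^{(l)}\|_R.
\]
Likewise $\|w^{(l)}\|_2\lesssim r(B)\gamma^l\|Su\|_R$, which tends to $0$. Summing over $l$ and using \eqref{incr} and the Cauchy--Schwarz inequality,
\[
r(B)^{-2}\|w_B\|_2^2\lesssim\sigma_B^2+\sum_{l\ge0}\gamma^l\Delta_{l+1}(B)^2.
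\]
A given cell contributes to $\Delta_{l+1}(B)$ for at most $l+1$ balls $B$. Proposition \ref{dep} and \eqref{sum} finish the proof.
\end{proof}

\subsection{Gluing}
For $k\le k_0$, let $\beta_k^2$ be the sum of $r(B)^{-2}\|w_B\|_2^2$ over the balls of $\mathcal B$ of radius $5\cdot2^k$. Thus $\sum_{k\le k_0}\beta_k^2\lesssim\|Su\|_2^2$.

\begin{lem}\label{glue}
For $k\le k_0$ one can write $Su=Sw+F'+F''$, where $w\in\V$, $AF'\in\mathcal D(S^*)$ and
\[
2^{-k}\|w\|_2+2^k\|S^*AF'\|_2+\|F''\|_2\lesssim\beta_k.
\]
\end{lem}
\begin{proof}
Let $B_i=B(x_i,2^k)$ for $x_i\in\Xi_k$. Let $(\chi_i)$ be a Lipschitz partition of unity, with $\chi_i\ge0$ vanishing outside $2B_i$ and $|d\chi_i|\lesssim2^{-k}$. Write $w_i=w_{5B_i}$ and $v_i=u-w_i$, and set
\[
w=\sum\chi_iw_i,\qquad F'=\sum\chi_iSv_i,\qquad F''=-\sum[S,\chi_i]w_i.
\]
By \eqref{cacc} and the bounded overlap of the balls, the first series converges in $\V$ and the other two in $L^2$. The decomposition of $Su$ follows from \eqref{leib}. The bounds for $w$ and $F''$ are immediate.

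Let $\psi\in\V$. Since $v_i$ is $L$-harmonic in $5B_i$, it satisfies $\langle ASv_i,S(\chi_i\psi)\rangle=0$. Therefore
\[
\langle AF',S\psi\rangle=-\sum_i\langle ASv_i,[S,\chi_i]\psi\rangle.
\]
As $\sum_i[S,\chi_i]=0$, on $B_j$ we may replace $v_i$ by $v_i-v_j=w_j-w_i$ in the integrand. Only the indices $i$ with $2B_i\cap B_j\ne\emptyset$ matter. For these $2B_j\subset5B_i$, so $w_j-w_i$ is $L$-harmonic in $2B_j$, and \eqref{cacc} gives
\[
\|S(w_j-w_i)\|_{B_j}\lesssim2^{-k}(\|w_i\|_2+\|w_j\|_2).
\]
Summing over $j$ yields $|\langle AF',S\psi\rangle|\lesssim2^{-k}\beta_k\|\psi\|_2$.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem \ref{T2}]
Let $u\in\V$ and $2^{k-1}<t\le2^k$ with $k\le k_0$. We have $u-J_tu=t^2J_tS^*ASu$, so Lemma \ref{glue} gives
\[
u-J_tu=(w-J_tw)+t^2J_tS^*AF'+t^2J_tS^*AF''.
\]
Each term has norm at most $Ct\beta_k$. Hence
\[
\int_0^{2^{k_0}}\|u-J_tu\|_2^2\,\frac{dt}{t^3}\lesssim\sum_{k\le k_0}\beta_k^2\lesssim\|Su\|_2^2.
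\]
The integral over $t>2^{k_0}$ is at most $C4^{-k_0}\|u\|_2^2$. Take $2^{k_0}\simeq r_0$ if $r_0<\infty$, and let $k_0\to\infty$ otherwise. By \eqref{mc}, $\V\subset\mathcal D(L^{1/2})$ and
\begin{equation}\label{half}
\|L^{1/2}u\|_2\lesssim\|Su\|_2+r_0^{-1}\|u\|_2.
\end{equation}

The same holds for $L^*=S^*A^*S$. Following Lions \cite{Li}, we write for $u\in\mathcal D(L)$
\[
\lambda\|Su\|_2^2\le\re\langle L^{1/2}u,(L^*)^{1/2}u\rangle\lesssim\|L^{1/2}u\|_2\big(\|Su\|_2+r_0^{-1}\|u\|_2\big).
\]
Thus $\|Su\|_2\lesssim\|L^{1/2}u\|_2+r_0^{-1}\|u\|_2$. Since $\mathcal D(L)$ is a core for $L^{1/2}$ and $S$ is closed on $\V$, this extends to $\mathcal D(L^{1/2})$, which is therefore contained in $\V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For Dirichlet conditions, if $u\in\V$, then $|u|$ extended by zero belongs to $W^{1,2}(M)$. Proposition \ref{FK} and \eqref{dia} give $(S)$ with $r_0=\infty$, and Theorem \ref{T2} applies.
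\end{proof}

\section{Case of Dirac operators}
We prove Theorem \ref{T3}. As $M$ is complete, $D$ is essentially self-adjoint on $C_0^\infty(M;E)$. With $S=(\nabla,V^{1/2})$, the hypothesis gives $\|Du\|_2=\|Su\|_2$. So the domain of $D$ is the Dirichlet space $\V$ for $\Omega=M$.

In sections 4.3, 5, 6.1 and 6.2, the operator $S$ entered only through its closedness, \eqref{leib} with $|[S,\chi]|\le|d\chi|$, \eqref{fried}, \eqref{cacc} and Proposition \ref{comp}. We check these with $D$ in place of $S$ and $E$ in place of $E'$.
\begin{itemize}
\item The operator $D$ is of first order, and its symbol at a covector $\xi$ has norm $|\xi|$. This gives \eqref{leib}, and hence \eqref{cacc}.
\item Inequality \eqref{fried} follows from $\|Du\|_2=\|Su\|_2$.
\item Let $h$ be harmonic in $B$ for the form $\|Du\|_2^2$, and put $Z=Dh$. Then $DZ=0$ in $B$, so $Z$ is smooth there and $(\nabla^*\nabla+V)Z=0$. After multiplication by a smooth cutoff, $Z$ is harmonic in $\frac18B$ in the sense of section 3. Lemma \ref{rh} gives $(\av_{B/16}|Z|^2)^{1/2}\lesssim\av_B|Z|$. Lemma \ref{hrel}, applied on $\frac1{16}B$ to a finite family of such sections $Z$, is then the analogue of Proposition \ref{comp}.
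\end{itemize}
Consequently, for $u\in\V$ and $k\le k_0$, we can write $Du=Dw+F'+F''$ with
\[
2^{-k}\|w\|_2+2^k\|DAF'\|_2+\|F''\|_2\lesssim\beta_k,\qquad\sum_{k\le k_0}\beta_k^2\lesssim\|Du\|_2^2.
\]

The operators $DA$ and $AD$ are bisectorial, and $L^2$ is the topological direct sum of the kernel of $DA$ and the closure of the range of $D$ (see \cite{AAM}). Put $\Psi_t=tDA(1+t^2(DA)^2)^{-1}$. Then $\|\Psi_tF''\|_2\lesssim\|F''\|_2$ and $\|\Psi_tF'\|_2\lesssim t\|DAF'\|_2$, while
\[
\Psi_tDw=t^{-1}A^{-1}\big(w-(1+t^2(AD)^2)^{-1}w\big).
\]
Hence $\|\Psi_tDu\|_2\lesssim\beta_k$ for $2^{k-1}<t\le2^k$. Summing over $k$ and letting $k_0\to\infty$ proves \eqref{quad} on the range of $D$, and so on its closure. Since $\Psi_t$ vanishes on the kernel of $DA$, \eqref{quad} holds on all of $L^2$.

Finally, the adjoint $A^*D$ of $DA$ is similar to $DA^*$, so it satisfies the same estimate. These two quadratic estimates imply the boundedness of the holomorphic functional calculus \cite{Mc,AKM}. \qed

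\end{document}
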